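# Unique inversion of the metric and the nonlinearity in semilinear wave equations on $C^{1,1}$ Lorentzian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that local measurements of a semilinear wave equation determine an unknown time-dependent Lorentzian metric of class $C^{1,1}$, the potential and the nonlinearity in the whole causal diamond, up to the conformal gauge. Cut points and conjugate points are allowed. The nonlinearity is only Lipschitz in spacetime and need not be analytic in the unknown. It is either quadratic, or nowhere a quadratic polynomial. The proof uses exact solutions that focus at a point in place of distorted plane waves and Gaussian beams.

## 1. Introduction

Let $(M,g)$ be a globally hyperbolic spacetime of dimension $1+3$. An observer chooses the source $f$ in
$$\Box_g u+N(x,u)=f \tag{1.1}$$
inside a thin tube $\mho$ and records $u$ in the same tube. There are two inverse problems: to find the metric $g$, and to find the nonlinearity $N$, whose linear part is the potential.

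Kurylev–Lassas–Uhlmann [KLU] introduced higher order linearization and recovered the conformal class of $g$ for a quadratic nonlinearity. Lassas–Uhlmann–Wang [LUW] and Hintz–Uhlmann–Zhai [HUZ] recovered Taylor coefficients of $N$ of order at least two. Three-wave interactions were introduced in [CLOP]. They were used by Feizmohammadi–Oksanen [FO] to recover the potential of a cubic equation, and by Feizmohammadi–Lassas–Oksanen [FLO] to recover the metric. Recently Chen–Lu–Zhang [CLZ] recovered an analytic nonlinearity together with its potential, for a known metric without null cut points.

All these works take smooth coefficients. They rely on conormal distributions or Gaussian beams, and the potential is read from a subleading term of an asymptotic expansion. In [CLZ], smoothness in $x$ and analyticity in $u$ are listed among the constraints that the method appears to require. Yet curvature jumps wherever matter meets vacuum, and the metric there is no better than $C^{1,1}$. Rough *time-independent* metrics can be recovered by the boundary control method [AKKLT, HL], but the unique continuation behind that method fails for time-dependent coefficients [A]. Rough nonlinearities have been recovered in flat space [AT].

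This paper solves both inverse problems at once for $C^{1,1}$ metrics. Below this regularity, light rays can branch and the Strichartz estimates can fail [SS].

### 1.1. Lorentzian geometry

Let $M=\mathbb R\times\Sigma$, with $\Sigma$ a smooth 3-manifold, and write $x=(t,x')$. The metric has signature $(-,+,+,+)$ and is locally $C^{1,1}$. The field $\partial_t$ is future timelike, and the slices $\{t\}\times\Sigma$ are spacelike Cauchy hypersurfaces. The symbols $\le$, $<$, $\ll$, $J^\pm$, $I^\pm$ have their usual meaning. We use the following facts of $C^{1,1}$ causality theory [KSSV, M].

- The geodesic flow is locally Lipschitz, and convex normal neighbourhoods exist.
- The relation $\ll$ is open, $\le$ is closed, and causal diamonds are compact. Each of $x\le y\ll z$ and $x\ll y\le z$ implies $x\ll z$.
- If $x<y$ but not $x\ll y$, every causal curve from $x$ to $y$ is an unbroken null geodesic. We call it *optimal*.

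### 1.2. The wave equation and local measurements

Let $\mathsf B\subset\Sigma$ be a ball with closure in a coordinate chart, and put
$$\mho=(0,T)\times\mathsf B,\qquad \mathbb D=I^+(\mho)\cap I^-(\mho).$$
We use the sign $\Box_g=-\operatorname{div}_g\nabla_g$. The function $N:M\times\mathbb R\to\mathbb R$ is smooth in $u$, satisfies $N(x,0)=0$, and every $\partial_u^kN$ is locally Lipschitz in $(x,u)$. We assume one of the following.

- **(I)** For no $x$ is $N(x,\cdot)$ a polynomial of degree at most two.
- **(II)** $N=q_1(x)u+q_2(x)u^2$, where $q_2$ vanishes nowhere.

Let $E^s$ have the norm $\sup_t(\|u\|_{H^s}+\|\partial_tu\|_{H^{s-1}})$. A real $f\in H^1$ with compact support in $\mho$ is *admissible* if (1.1), with zero Cauchy data at $t=0$, has a solution $u_f\in E^2$ for $0\le t\le T$. The source-to-solution map is $Lf=u_f|_\mho$.

### 1.3. Unique inversion of the metric and the nonlinearity

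**Theorem 1.1.** *Let $(M^{(j)},g^{(j)},N^{(j)})$, $j=1,2$, be as above, with the same tube $\mho$ and with $g^{(1)}=g^{(2)}$ on $\mho$. Suppose that $L^{(1)}f=L^{(2)}f$ whenever $f$ is admissible for both equations.*

*Then there are a $C^1$ diffeomorphism $\Phi:\mathbb D^{(1)}\to\mathbb D^{(2)}$ and a positive function $c\in C\cap H^1_{\rm loc}(\mathbb D^{(1)})$, with $\Box_{g^{(1)}}c$ continuous, such that $\Phi=\mathrm{id}$ and $c=1$ on $\mho$, and*
$$\Phi^*g^{(2)}=c^2g^{(1)},\qquad c^3N^{(2)}(\Phi(x),u)=N^{(1)}(x,cu)+(\Box_{g^{(1)}}c)\,u \tag{1.2}$$
*for all $x\in\mathbb D^{(1)}$ and $u\in\mathbb R$. If the two spacetimes are the same, then $N^{(1)}=N^{(2)}$ on $\mathbb D\times\mathbb R$.*

**Remark 1.2.** The relations (1.2) are the usual conformal gauge, under which $u\mapsto c\,(u\circ\Phi)$ carries solutions to solutions. If $N^{(1)}=N^{(2)}=u^m$ with $m\ge2$ and $m\ne3$, they force $c=1$, so $\Phi$ is an isometry.

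**Remark 1.3.** The proof uses only the set $\mathscr C$ of sources that can be joined to $0$ by a polygonal path of sources admissible for both equations. Suppose that $u\mapsto N^{(j)}(\cdot,u)$ is real analytic with values in the locally Lipschitz functions, as it is for polynomials. Then $L^{(j)}$ is analytic, and it suffices to assume $L^{(1)}f=L^{(2)}f$ for small $f$.

**Remark 1.4.** One case of [CLZ] is not covered: $N(x,\cdot)$ quadratic at some points and of higher degree at others. At this regularity, our error bounds at the latter points exceed the signal from the former.

### 1.4. Methodologies

*Focusing waves.* We use exact linear waves of wavelength $h$ that focus at a point $y$. They are close to explicit flat waves only very near $y$. Elsewhere we use just two facts: they obey the $L^4$ Strichartz estimate, and the part that leaves the expected bundle of rays has relative size $O(h^{9/10})$. Both facts also hold in the second spacetime, whatever its caustics.

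*The 3-wave linearization.* We linearize at an arbitrary solution $u_f$. The interaction at $y$ has size $h^4$ in case (I) and $h^6$ in case (II). It shows which light rays meet, and this gives $\Phi$. Intersections of rays are used in a related way in [FLO].

*The 3-wave linearization, revisited.* The leading term gives $\partial_u^3N(y,u_f(y))$. For quadratic and cubic polynomials this says nothing about $u_f(y)$, and we need the next order in $h$. That order has no usable expansion in a rough metric. We therefore subtract the response at $f=0$, which cancels the rough terms and leaves a phase shift along broken light rays. Broken ray integrals, and the limit of nearly parallel incoming rays, come from [CLOP, FO].

*Recovery of the equation.* These identities show that the nonlinear waves of the two equations are proportional throughout the diamond, and (1.2) follows. To reach all values of $u$ we use concentrated waves of finite amplitude; compare [SBS, HKV] in flat space.

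### 1.5. Structure of the paper

Section 2 collects the analytic and geometric tools. Section 3 studies the interaction, and Section 4 constructs $\Phi$. Section 5 recovers the waves, and Section 6 completes the proof.

## 2. Preliminaries

### 2.1. Energy and Strichartz estimates

Fix a smooth density $dx=dt\,dx'$, the same for both spacetimes on $\mho$, and use charts in which it is Lebesgue measure. Put $\varrho=dV_g/dx$ and
$$\mathcal L=\varrho\,\Box_g=-\partial_j\mathbf g^{jk}\partial_k,\qquad p(x,\xi)=\mathbf g^{jk}\xi_j\xi_k,\qquad\langle u,v\rangle=\int uv\,dx .$$
The forward and backward solution operators $G^\pm$ of $\mathcal L$ are transposes of each other, and $\operatorname{supp}G^\pm F\subset J^\pm(\operatorname{supp}F)$. Norms are taken over a fixed compact part of a time slab. The spaces $L^r$ refer to spacetime, and in $L^rH^s$ the first exponent refers to time.

Let $\|\cdot\|_*$ be the norm dual to $E^1$. It is dominated by the $L^1H^{-1}$ norm and by the spacetime $H^{-1}$ norm. The standard energy estimates and their duals are
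$$\|G^\pm F\|_{E^{r+1}}\lesssim\|F\|_{L^1H^r}\ \ (r=0,1),\qquad \|G^\pm F\|_{L^\infty L^2}\lesssim\|F\|_*,\qquad\|G^\pm F\|_{L^\infty H^{-1}}\lesssim\|F\|_{L^1H^{-2}}. \tag{2.1}$$
We also have $E^2\subset C^{0,1/2}$ and
$$\|u\|_{L^\infty}\lesssim\|u\|_{E^1}^{1/2}\|u\|_{E^2}^{1/2}. \tag{2.2}$$

We use the theorem of Smith and Tataru [S1, T]: *if $\mathcal Lu=0$, then $\|u\|_{L^4}\lesssim\|u(t_0)\|_{H^{1/2}}+\|\partial_tu(t_0)\|_{H^{-1/2}}$, uniformly for uniformly hyperbolic coefficients bounded in $C^{1,1}$.* Duality and the Christ–Kiselev lemma [CK] give
$$\|G^\pm F\|_{L^4}+\|G^\pm F\|_{E^{1/2}}\lesssim\|F\|_{L^{4/3}}. \tag{2.3}$$
Split a function in $E^{1/2}$ at spatial frequency $\lambda$. The low part is $O(\lambda^{1/2})$ in $E^1$ and the high part is $O(\lambda^{-1/2})$ in $L^\infty L^2$. Dualizing (2.3) and optimizing in $\lambda$ gives
$$\|G^\pm F\|_{L^4}\lesssim\|F\|_{L^1L^2}^{1/2}\,\|F\|_*^{1/2}. \tag{2.4}$$

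For admissible $f$, put
$$n_k^f=\varrho\,\partial_u^kN(x,u_f).$$
Only times before the last receiver will matter, so we cut these functions off smoothly just before $t=T$. They belong to $C^{0,1/2}\cap L^\infty W^{1,3}$, so they act as multipliers on $H^s$ for $|s|\le1$. Let $G_f^\pm$ be the solution operators of $\mathcal L+n_1^f$. They satisfy (2.1), (2.3) and (2.4), by Gronwall's inequality, duality and the identity $G_f^\pm=G^\pm-G_f^\pm n_1^fG^\pm$. By the implicit function theorem, admissibility is an open condition and $f\mapsto u_f\in E^2$ is smooth.

### 2.2. Propagation along light rays

Let $h\to0$ and fix $\beta=9/10$. Set
$$|F|_h=h^{-1/2}\|F\|_{L^1L^2}+h^{-3/2}\|F\|_*,\qquad \|u\|_h=h^{-3/2}\|u\|_{L^\infty L^2}+h^{-1/2}\|u\|_{E^1}+h^{-1}\|u\|_{L^4}.$$
Then $\|G^\pm F\|_h\lesssim|F|_h$, and the same holds for $G_f^\pm$.

The letter $B$ denotes a semiclassical pseudodifferential operator with compactly supported kernel and with compact microsupport $\mathrm{WF}(B)$ away from the zero section. It is a *cutoff for* a compact set $\Gamma\subset T^*M$ if its full symbol is $1$ near $\Gamma$. Such operators are bounded on every $L^r$, and $[B,\psi]=O(h^\nu)$ on $L^r$ when $\psi\in C^{0,\nu}$. The projection $T^*M\to M$ is $\pi$.

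Write $H_p=\sum\psi_\alpha Y_\alpha$, with Lipschitz functions $\psi_\alpha(x)$ and smooth vector fields $Y_\alpha$. In a chart,
$$[\mathcal L,B]u=-\partial_j([\mathbf g^{jk},B]\partial_ku)-\partial_j(\mathbf g^{jk}[\partial_k,B]u)-[\partial_j,B](\mathbf g^{jk}\partial_ku).$$
Expand $\mathbf g$ to first order in the kernel of $[\mathbf g^{jk},B]$; the remainder is $O(|x-\tilde x|^2)$. If $b$ is the principal symbol of $B$ and $\|u\|_{L^2}+\|h\nabla u\|_{L^2}\lesssim1$, we obtain
$$h[\mathcal L,B]u=-i\sum\psi_\alpha\mathrm{Op}(Y_\alpha b)u+O_{L^2}(h), \tag{2.5}$$
$$\|[\mathcal L,B]u\|_{H^{-1}}+h\|[\mathcal L,B]u\|_{L^2}\lesssim\|B'u\|_{L^2}+h, \tag{2.6}$$
where $B'$ is any cutoff for $\mathrm{WF}(B)\cap\mathrm{WF}(1-B)$.

If $p\neq0$ on $\mathrm{WF}(B)$, let $Q$ be the operator given in charts by the kernel
$$h^2(2\pi h)^{-4}\int e^{i(x-\tilde x)\cdot\xi/h}\,\frac{b(\tilde x,\xi)}{p(\tilde x,\xi)}\,d\xi ,$$
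cut off near the diagonal. Since $\mathbf g$ is Lipschitz,
$$Q=O(h^2),\qquad \mathcal LQ=B+O(h)\qquad\text{on every }L^r. \tag{2.7}$$

The next lemma is a semiclassical form of the known propagation theorems for rough metrics [S2, R]. We prove it in the form needed here.

**Lemma 2.1.** *Suppose that $|F|_h\lesssim1$, and that $|(1-B)F|_h\lesssim h^\beta$ for every cutoff $B$ for a compact set $\Gamma_0$. Let $\Gamma$ consist of $\Gamma_0$ and the forward bicharacteristics from $\Gamma_0\cap\{p=0\}$. Then*
$$\|(1-B)G^+F\|_h\lesssim h^\beta$$
*for every cutoff $B$ for $\Gamma$. For fixed $B$, the bound is uniform for metrics bounded in $C^{1,1}$ and sufficiently $C^1$-close to $g$. The analogous statement holds for $G^-$.*

*Proof.* We may replace $F$ by $B_0F$, where $B_0$ is a cutoff for $\Gamma_0$ with microsupport as close to $\Gamma_0$ as we like, and enlarge $\Gamma$ accordingly. Put $u=h^{-3/2}G^+F$. Since
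$$(1-B)G^+F=G^+\big((1-B)F-[\mathcal L,B]G^+F\big),$$
it suffices by (2.6) to prove that $u=O_{L^2}(h^\beta)$ microlocally near each nonzero covector $\rho\notin\Gamma$. If $p(\rho)\ne0$, the transpose of (2.7) gives $O(h)$.

Let $p(\rho)=0$. The backward bicharacteristic from $\rho$ avoids $\Gamma$ and reaches a region where $u=0$. Approximate $\pm H_p$, oriented to the future, within $\epsilon$ by a smooth vector field with a uniform Lipschitz bound. Take flow-box coordinates $(s,z)$ for that field, with $\rho=(s_0,0)$ and with $s=0$ in the region where $u=0$. Their first derivatives are bounded uniformly in $\epsilon$. Put
$$\varphi=s-s_0-\delta+|z|^2/\delta,\qquad b=\chi(s)e^{1/\varphi}\,1_{\varphi<0},\qquad e=-b/\varphi,$$
where $\chi$ rises from $0$ to $1$ near $s=0$. Choose first $\delta$ and then $\epsilon$ small. Then $b$ is supported close to the bicharacteristic, and $\pm H_p\varphi\ge1/2$ on its support. Where $\chi=1$ we have $bH_pb=-(H_p\varphi)e^2$.

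Now use $\operatorname{Im}(\mathcal LBu,Bu)=0$ with $B=\mathrm{Op}(b)$, and apply (2.5). Moving $\psi_\alpha$ past a pseudodifferential operator costs $O(h)$. Thus, with $E=\mathrm{Op}(e)$,
$$\Big|\operatorname{Re}\sum\big(\psi_\alpha\mathrm{Op}(Y_\alpha\varphi)Eu,Eu\big)\Big|\lesssim h\|\tilde Eu\|_{L^2}+O(h^\infty),$$
where $\tilde E$ is a cutoff for $\operatorname{supp}b$. Approximate the $\psi_\alpha$ uniformly by smooth functions and apply Gårding's inequality. This gives
$$\|Eu\|_{L^2}^2\lesssim h\|\tilde Eu\|_{L^2}+O(h^\infty).$$
So a bound $O(h^{\beta'})$ off $\Gamma$ improves to $O(h^{(1+\beta')/2})$. Four steps from $\beta'=0$ suffice. Only finitely many escape functions are used, and their properties persist under small $C^1$ perturbations of the metric. ∎

**Definition 2.2.** A family $v$ is a *wave of order $\nu$ on $\Gamma$* if $\|v\|_{L^2}\lesssim h^{3/2}$, $\|v\|_{L^4}\lesssim h$, and $\|(1-B)v\|_{L^4}\lesssim h^{1+\nu}$ for every cutoff $B$ for $\Gamma$.

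### 2.3. Focusing waves

Let $\zeta$ be a null covector at $y$. A *profile* is a smooth function $a$ supported in a small neighbourhood of $\zeta$. Write $\|a\|$ for its $L^2$ norm on the cone $p(y,\cdot)=0$. Let $\Gamma_a$ be the union of the bicharacteristics through $\{y\}\times\operatorname{supp}a$. With $\chi=1$ near $y$, put
$$k=h^{-2}\chi(x)\,\check a\Big(\frac{x-y}h\Big),\qquad z=(G^+-G^-)k .$$
Lemma 2.1 applies to $k$ with $\Gamma_0=\{y\}\times\operatorname{supp}a$. For the metric frozen at $y$, the analogue of $z$ is
$$W(X)=c_0\int e^{iX\cdot\xi}a(\xi)\,\delta(p(y,\xi))\,d\xi,\qquad c_0\ne0 .$$

**Lemma 2.3.**

*(a) We have $z(y+hX)\to W(X)$ locally uniformly. The gradients converge in $L^2(dX')$, uniformly for bounded $X^0$. The energy norm of $z$ is, at all times, asymptotically comparable to $h^{1/2}\|a\|$.*

*(b) Let $\mathcal K\subset\mathbb R^4$ be a closed cone that meets the lines $\mathbb R\,\partial_\xi p(y,\xi)$, $\xi\in\operatorname{supp}a$, only at $0$. For some $\delta>0$,*
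$$\|z\|_{L^4(\{x-y\in\mathcal K,\ Rh<|x-y|<\delta\})}\lesssim hR^{-\beta}\qquad(R\ge1).$$

*Proof.* (a) Suppose first that $\check a$ is replaced by a compactly supported function. For $|t-t(y)|\lesssim h$, the difference between $G^\pm k$ and its frozen analogue solves the equation with a source of size $O(h^{-1})$ supported in a ball of radius $O(h)$. Its energy norm is $O(h^{3/2})$. The general case follows by approximating $\check a$ in $L^1L^2$. The rescaled functions are bounded in $E^2$, which gives locally uniform convergence. The last claim follows from the energy estimate in both time directions.

(b) Rescale $x=y+\tau\tilde x$, with $h\le\tau\le\delta$. The parameter $h$ becomes $h/\tau$. The rescaled metrics are bounded in $C^{1,1}$ and are $C^1$-close to the frozen one. The part of the source outside a unit ball contributes $O((h/\tau)^\infty)$. Lemma 2.1 therefore bounds the $L^4$ norm of $z$ on $\{x-y\in\mathcal K,\ \tau<|x-y|<2\tau\}$ by $Ch(h/\tau)^\beta$. Sum over dyadic $\tau$. ∎

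Suppose that the geodesic of $\zeta$ passes through $x_*\in\mho$ before $y$. Let $\sigma(t)$ increase smoothly from $0$ to $1$ on $[t_*,t_*+\eta]$, where $t_*=t(x_*)$. Let $B_*$ be a cutoff for the part of $\Gamma_a$ over this interval, with microsupport in $\{\xi'\ne0\}$. If $\eta$ and $\operatorname{supp}a$ are small, its kernel can be supported in any given neighbourhood of $x_*$. We keep $B_*$ fixed when $\eta$ or $\operatorname{supp}a$ shrinks. Define the source
$$\phi[a]=B_*[\mathcal L,\sigma]z\in C_c^\infty(\mho).$$
The operator $[\mathcal L,\sigma]$ is of first order with Lipschitz coefficients, so Lemma 2.1 for $z$ gives $|(1-B_*)[\mathcal L,\sigma]z|_h\lesssim h^\beta$. It also shows that $\phi[a]$ satisfies the hypothesis of that lemma, with $\Gamma_0$ the part of $\Gamma_a$ over $[t_*,t_*+\eta]$. Hence
$$\|G^+\phi[a]-\sigma z\|_h\lesssim h^\beta,\qquad\|\phi[a]\|_{L^1H^r}\lesssim h^{1/2-r}\ \ (-2\le r\le1),\qquad\limsup_{h\to0}|\phi[a]|_h\le C\|a\|. \tag{2.8}$$
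Here $C$ is independent of $a$ and $\eta$, because $\|\sigma'\|_{L^1}=1$. If $x_*$ comes after $y$, we let $\sigma$ decrease on $[t_*-\eta,t_*]$ and use $G^-$.

The source $\phi[a]$ is built in one spacetime but can be used in both. In either one, $w[a]=G^\pm\phi[a]$ is a wave of order $\beta$ on the *bundle* $\Gamma$ of bicharacteristics issuing from $\Gamma_0$.

**Lemma 2.4.** *Write $w=w[a]$ and $w_f=G_f^\pm\phi[a]=w+h\tilde w_f$. Then $\|\tilde w_f\|_h\lesssim1$, the family $\tilde w_f$ is a wave of order $1/4$ on $\Gamma$, and*
$$\tilde w_f=-h^{-1}G^\pm(n_1^fw)+O_{L^4}(h^{3/2}).$$
*In particular, $\|(1-B)w_f\|_h\lesssim h^\beta$ for every cutoff $B$ for $\Gamma$.*

*Proof.* We have $\tilde w_f=-G_f^\pm F$ with $F=h^{-1}n_1^fw$. By (2.1) and (2.8), $\|w\|_{L^\infty H^{-1}}\lesssim h^{5/2}$, so $|F|_h\lesssim1$. Replacing $G_f^\pm$ by $G^\pm$ costs $O(\|G^\pm F\|_{L^2})=O(h^{3/2})$ in $E^1\subset L^4$.

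Let $B$ be a cutoff for $\Gamma$. Since $n_1^f\in C^{0,1/2}$, we have $\|(1-B)F\|_{L^2}\lesssim h$. Also $\|(1-B)F\|_*\lesssim h^{3/2}$. Thus (2.4) gives $\|G^\pm(1-B)F\|_{L^4}\lesssim h^{5/4}$. Lemma 2.1 applies to $BF$, and $\mathrm{WF}(B)$ can be taken arbitrarily close to $\Gamma$. ∎

**Lemma 2.5.** *Let $y\in\mathbb D^{(1)}$. There are real sources $f_h$, and functions $v_h^{(j)}$ bounded uniformly in $h$ with $v_h^{(1)}(y)\to1$, such that the following holds. For all $f\in\mathscr C$ and $\alpha\in\mathbb R$, we have $f+\alpha f_h\in\mathscr C$ for small $h$, and*
$$\big\|u^{(j)}_{f+\alpha f_h}-u^{(j)}_f-\alpha v_h^{(j)}\big\|_{L^\infty}\to0\qquad(j=1,2).$$
*In particular, the values $u_f^{(1)}(y)$, $f\in\mathscr C$, fill $\mathbb R$.*

*Proof.* Take a null geodesic from $\mho$ to $y$, which exists by Lemma 2.6(a) below, and a profile with $W(0)=1$. Put $f_h=\operatorname{Re}\phi[a]/\varrho$ and $v_h=\operatorname{Re}G^+\phi[a]$. The claims about $v_h$ follow from (2.2), (2.8) and Lemma 2.3(a).

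Write the solution as $u_f+Z$, with $Z=\alpha v_h+r$. As long as $|r|\le1$, the function $N(\cdot,u_f+Z)-N(\cdot,u_f)$ has $H^s$ norm at most $C\|Z\|_{H^s}$ at each time, for $s=0,1$. Gronwall's inequality gives $\|r\|_{E^1}\lesssim h^{3/2}$ and $\|r\|_{E^2}\lesssim h^{1/2}$. So $r=O(h)$ by (2.2), and the solution continues up to time $T$. This is uniform for bounded $\alpha$, so the segment from $f$ to $f+\alpha f_h$ is admissible. The last claim follows from the intermediate value theorem. ∎

### 2.4. Broken geodesics

Write $I_\mho^\pm(y)=I^\pm(y)\cap\mho$. A *configuration at* $y\in\mathbb D$ consists of pairwise non-parallel null covectors $\zeta_1,\dots,\zeta_4$ at $y$ with sum zero, and points $x_k\in\mho$ on their geodesics $\gamma_k$. We require that:

- $x_1,x_2,x_3<y<x_4$;
- $\gamma_1$ is optimal from a point slightly before $x_1$ to $y$;
- $\gamma_4$ is optimal from $y$ to a point slightly after $x_4$.

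**Lemma 2.6.** *Let $y\in\mathbb D$. The following statements hold, and so do the time reverses of (a) and (d).*

*(a) If $x\in I^-_\mho(y)$, there are optimal segments with infinitely many directions at $y$, starting at points that can be reached from $x$ by timelike curves in $\mho$.*

*(b) Any three geodesics $\gamma_1,\gamma_2,\gamma_4$ through $y$ with distinct directions and the properties listed above can be completed to a configuration. If $\gamma_1$ and $\zeta_4$ are fixed, the rest can be chosen so that $\gamma_2,\gamma_3\to\gamma_1$ and $|\zeta_k|\to\infty$ for $k=1,2,3$.*

*(c) In a configuration, $\gamma_k\cap J^+(x_1)\cap J^-(x_4)=\{y\}$ for $k=2,3$.*

*(d) The map $y\mapsto I_\mho^-(y)$ is injective on $\mathbb D$.*

*Proof.* (a) Every vertical line near $x$ contains a point of $I^-(y)$ reached from $x$ by a timelike curve in $\mho$. Unless the line contains $y$, its last point in $J^-(y)$ lies in $\mho$ and is joined to $y$ by an optimal segment. Finitely many geodesics cannot meet all these lines.

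(b) The null directions in the span of three distinct null directions form a conic. In a suitable basis they are $(1,s,s^2)$ and $(0,0,1)$, the latter being $\zeta_4$. For distinct $s_1,s_2,s_3$, the covectors
$$\zeta_k=-\prod_{l\ne k}(s_k-s_l)^{-1}\,(1,s_k,s_k^2)$$
sum to $-\zeta_4$. Choose $s_3$ near $s_1$, so that $\gamma_3$ also comes from $\mho$. For the second claim, let $s_2,s_3\to s_1$.

(c) Suppose that $q\in\gamma_k$ and $x_1\le q<y$. Follow $\gamma_1$ from slightly before $x_1$ to $x_1$, go on to $q$, and then follow $\gamma_k$ to $y$. By optimality this curve is an unbroken geodesic, so $\gamma_k=\gamma_1$, a contradiction. The case $y<q\le x_4$ is symmetric.

(d) Suppose that $I_\mho^-(y)=I_\mho^-(\tilde y)$ and $t(y)\le t(\tilde y)$. Take an optimal segment from $x\in\mho$ to $y$, and a point $x_1$ on it slightly after $x$. Then $x_1$ lies in the closure of $I_\mho^-(\tilde y)$, while $x\notin I^-(\tilde y)$. So the causal curve from $x$ through $x_1$ to $\tilde y$ is a geodesic, and $\tilde y$ lies on the continuation of our segment.

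The same is true for a second optimal segment with another direction at $y$. If $\tilde y\ne y$, follow the first segment to $y$ and the second geodesic from $y$ to $\tilde y$. This curve has a corner, so $x\ll\tilde y$, a contradiction. ∎

## 3. The 3-wave linearization

From now on the hypotheses of Theorem 1.1 hold. A null direction over $\mho$ defines a forward ray and a backward ray in each spacetime. We say that these rays *correspond*.

**Proposition 3.1.** *The two nonlinearities are of the same type, (I) or (II). Given a configuration in $M^{(1)}$, consider in $M^{(2)}$ the corresponding forward rays from $x_1,x_2,x_3$ and the backward ray from $x_4$. These four rays have a common point.*

We first show that no two of these rays are tangent.

**Lemma 3.2.** *Two null directions over $\mho$ lie on the same geodesic in $M^{(1)}$ if and only if they do in $M^{(2)}$.*

*Proof.* Suppose that they lie on the same geodesic in one spacetime but not in the other. Use a source $k$ from Section 2.3 at the earlier direction, with a narrow profile. The waves $G_0^+k$ of the two equations agree on $\mho$, since they are given by the derivative of $L$ at $0$. In $E^1$ they differ from $G^+k$ by $O(h^{3/2})$. By Lemmas 2.1 and 2.3(a), the energy norm microlocally near the later direction is comparable to $h^{1/2}$ in the first spacetime and is $O(h^{1/2+\beta})$ in the other. This is a contradiction. ∎

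Given a configuration, choose profiles $a_k$ near $\zeta_k$ and sources $\phi_k=\phi[a_k]$ near $x_k$. The fourth source is used backwards. In each spacetime we obtain waves $w_k$ and $w_{k,f}$ on bundles $\Gamma_k$. We take the supports so small that covectors of different bundles over the same point are never parallel. This is possible by Lemma 3.2.

Differentiate $L$ at $f\in\mathscr C$ in the directions $\phi_k/\varrho$, $k=1,2,3$, extending the derivative complex multilinearly, and pair the result with $\phi_4$. We find that
$$\mathcal I(f)=-\int n_3^f\prod_{k=1}^4w_{k,f}\,dx+\sum\big\langle G_f^+(n_2^fw_{k,f}w_{l,f}),\,n_2^fw_{m,f}w_{4,f}\big\rangle \tag{3.1}$$
is the same for both equations. The sum runs over the three pairs $\{k,l\}\subset\{1,2,3\}$, and $m$ is the remaining index. By (2.3), the sum is $O(h^5)$. The next lemma improves this bound.

The sum of two non-parallel null covectors is not null. So the fibrewise sum $\Gamma_k+\Gamma_l$ avoids $\{p=0\}$. Let $Q_{kl}$ be the operator (2.7) for a cutoff $B_{kl}$ for this set.

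**Lemma 3.3.** *Let $0<\nu,\nu'\le\beta$, and let $n$ be Hölder continuous of order $\max(\nu,\nu')$. Let $v_k,v_l$ be waves of order $\nu$, and $v_m,v_4$ waves of order $\nu'$, on the respective bundles. Put $Z=nv_kv_l$ and $Z'=nv_mv_4$. Then*
$$\langle G_f^+Z,Z'\rangle=\langle Q_{kl}Z,Z'\rangle+O\big(h^{6+\nu}+h^{5+\nu+\nu'}\big),\qquad\langle Q_{kl}Z,Z'\rangle=O(h^6).$$
*If $n$ is Lipschitz and the four waves are among the $w_{\cdot,f}$ and $w_{\cdot,0}$, then also*
$$\|G_f^+Z\|_{L^2}+\|G_f^-Z'\|_{L^2}\lesssim h^{8/3+\beta}. \tag{3.2}$$

*Proof.* We have $\|Z\|_{L^2}\lesssim h^2$ and $\|Z\|_{L^{4/3}}\lesssim h^{5/2}$. Write $G_f^+Z=Q_{kl}Z+G_f^+R$. By (2.7),
$$R=(1-B_{kl})Z+O(h)Z\qquad\text{in every }L^r.$$
Take cutoffs $B_k,B_l$ close to the bundles. Then $(1-B_{kl})(B_kv_k\cdot B_lv_l)=O(h^\infty)$, and commuting $n$ with $B_{kl}$ costs $O(h^\nu)$. Every other term contains a factor $(1-B)v=O_{L^4}(h^{1+\nu})$. Hölder's inequality gives
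$$\|R\|_{L^2}\lesssim h^{2+\nu},\qquad\|R\|_{L^{4/3}}\lesssim h^{5/2+\nu}.$$
Likewise $G_f^-Z'=Q_{m4}Z'+G_f^-R'$, with the same bounds for $R'$ and $\nu'$. Now
$$\langle G_f^+R,Z'\rangle=\langle R,Q_{m4}Z'\rangle+\langle R,G_f^-R'\rangle,$$
and the first claim follows from (2.7) and (2.3).

For (3.2), Lemma 2.4 gives $(1-B)v=O_{L^2}(h^{3/2+\beta})$, and interpolation gives $\|v\|_{L^3}\lesssim h^{7/6}$. Hence $\|R\|_*\lesssim\|R\|_{L^{6/5}}\lesssim h^{8/3+\beta}$, and similarly for $R'$. Apply (2.1). ∎

Define the *leading form* $\mathcal B_f$ and its degree $d$ by
$$\begin{aligned}&\text{(I)}\quad &&d=4,\quad&&\mathcal B_f(v_1,\dots,v_4)=-\int n_3^fv_1v_2v_3v_4\,dx,\\&\text{(II)}\quad &&d=6,\quad&&\mathcal B_f(v_1,\dots,v_4)=\sum\langle Q_{kl}(n_2v_kv_l),n_2v_mv_4\rangle .\end{aligned}$$
In case (II), $n_2$ is Lipschitz and independent of $f$, and $n_3=0$. Lemmas 2.4 and 3.3 give
$$|\mathcal B_f(v_1,\dots,v_4)|\lesssim h^{d-4}\prod\|v_k\|_{L^4},\qquad\mathcal I(f)=\mathcal B_f(w_1,\dots,w_4)+o(h^d). \tag{3.3}$$

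The kernel of $Q_{kl}$ is concentrated within distance $O(h)$ of the diagonal. Near any point outside $\bigcap\pi\Gamma_k$, one of the four waves is $o(h)$ in $L^4$. This gives the following *locality property*:

> If the $v_k$ are waves of positive order on the $\Gamma_k$, and one of them is multiplied by a continuous function vanishing on $\bigcap\pi\Gamma_k$, then $\mathcal B_f=o(h^d)$.

**Lemma 3.4.** *In $M^{(1)}$, for sufficiently small supports,*
$$h^{-d}\mathcal B_f(w_1,\dots,w_4)\to\int\kappa\,\prod_{k=1}^4a_k(\xi_k)\,d\mu .$$
*Here $\mu$ is a smooth positive measure on the manifold of quadruples of null covectors at $y$ near $(\zeta_k)$ with sum zero. In case (I), $\kappa$ is a nonzero constant times $n_3^f(y)$. In case (II), $\kappa$ is continuous and nowhere zero.*

*Proof.* By Lemma 2.6(c) and compactness, the four bundles have common base points only close to $y$. There, geodesics with different directions at $y$ do not meet again. So $\bigcap\pi\Gamma_k=\{y\}$, and by locality we may restrict to a small neighbourhood of $y$.

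For each pair $k\ne l$, choose cones as in Lemma 2.3(b) for $a_k$ and $a_l$ that together cover $\mathbb R^4$. By that lemma and (2.8), the rescaled product $(w_kw_l)(y+hX)$, restricted to this neighbourhood, converges in $L^2$ to $W_kW_l$. The rescaled operator $h^{-2}Q_{kl}$ converges strongly to a Fourier multiplier equal to $1/p(y,\xi)$ on the spectrum of $W_kW_l$. Plancherel's theorem gives the limit, with
$$d\mu=\delta\Big(\sum\xi_k\Big)\prod\delta(p(y,\xi_k))\,d\xi_k .$$
In case (II), $\kappa$ is a nonzero constant times $n_2(y)^2\sum p_{kl}^{-1}$, where $p_{kl}=p(y,\xi_k+\xi_l)\ne0$. This factor also appears in [LUW, HUZ, CLZ]. Since $p_{12}+p_{13}+p_{23}=p(y,\xi_4)=0$,
$$\sum p_{kl}^{-1}=-\frac{p_{12}^2+p_{13}^2+p_{23}^2}{2p_{12}p_{13}p_{23}}\ne0 .\qquad∎$$

*Proof of Proposition 3.1.* Take $a_k\ge0$ with $a_k(\zeta_k)>0$. If $N^{(1)}$ is of type (I), use Lemma 2.5 to choose $f$ with $n_3^f(y)\ne0$. Otherwise take $f=0$. For small supports, (3.3) and Lemma 3.4 show that $h^{-d}\mathcal I^{(1)}(f)$ has a nonzero limit.

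If $N^{(1)}$ is of type (I) and $N^{(2)}$ is of type (II), then $\mathcal I^{(2)}(f)=O(h^5)$, which is impossible. By symmetry the types agree. If the four rays in $M^{(2)}$ had no common point, then $\bigcap\pi\Gamma_k$ would be empty there for small supports. Locality would give $\mathcal I^{(2)}(f)=o(h^d)$, again a contradiction. ∎

## 4. Recovery of the conformal structure

**Proposition 4.1.** *There is a locally bi-Lipschitz homeomorphism $\Phi:\mathbb D^{(1)}\to\mathbb D^{(2)}$, equal to the identity on $\mho$, with*
$$I^\pm_\mho(\Phi(y))=I_\mho^\pm(y). \tag{4.1}$$
*It maps the part in $\mathbb D^{(1)}$ of every forward ray from $\mho$ onto the part in $\mathbb D^{(2)}$ of the corresponding ray, and preserves the order on it. Moreover, $\Phi^*g^{(2)}=\Omega^2g^{(1)}$ almost everywhere, for a locally bounded $\Omega>0$.*

*Proof.* Let $\gamma^{(1)}$ and $\gamma^{(2)}$ be corresponding forward rays, and let $x,z\in\mho$. We claim that
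$$\gamma^{(1)}\cap I^+(x)\cap I^-(z)\ne\emptyset\iff\gamma^{(2)}\cap I^+(x)\cap I^-(z)\neq\emptyset. \tag{4.2}$$
Take $y$ in the left-hand set, different from the initial point of the ray. Lemma 2.6(a),(b) gives a configuration at $y$ with $\gamma_2=\gamma^{(1)}$. It can be chosen with $x\ll x_1$ and $x_4\ll z$ along curves in $\mho$. The common point given by Proposition 3.1 lies in the right-hand set. The converse is symmetric.

*Construction of $\Phi$.* Let $y\in\gamma^{(1)}\cap\mathbb D^{(1)}$. For $x\in I_\mho^-(y)$, the set $\gamma^{(2)}\cap J^+(x)$ is a closed final segment of $\gamma^{(2)}$. For $z\in I^+_\mho(y)$, the set $\gamma^{(2)}\cap J^-(z)$ is a closed initial segment. By (4.2), each segment of the first kind meets each segment of the second kind. So all of them contain a common point $y'$. Since the sets $I_\mho^\pm(y)$ are open, $I_\mho^\pm(y)\subset I_\mho^\pm(y')$.

By symmetry there is $y''\in\gamma^{(1)}$ with $I_\mho^\pm(y')\subset I_\mho^\pm(y'')$. If $y''\le y$, then $I^-_\mho(y'')=I^-_\mho(y)$. If $y\le y''$, then $I^+_\mho(y'')=I^+_\mho(y)$. In both cases Lemma 2.6(d) gives $y''=y$. Hence $I_\mho^\pm(y')=I_\mho^\pm(y)$.

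By Lemma 2.6(d), this determines $y'$ independently of the ray. Every point of the diamond lies on a forward ray from $\mho$, so $\Phi(y)=y'$ defines a bijection. Its properties on rays follow from the construction and (4.1). For $y\in\mho$, (4.1) gives $y\le\Phi(y)\le y$, so $\Phi(y)=y$.

*Regularity.* If $y_n\to y$, the points $\Phi(y_n)$ eventually lie in a compact causal diamond. Any limit point has the same sets $I^\pm_\mho$ as $y$, because $\ll$ is open and $\le$ is closed. Thus $\Phi$ is continuous.

Near a given point, choose two Lipschitz fields of distinct null directions whose geodesics come from $\mho$. The two corresponding rays in $M^{(2)}$, parametrized by $t$, depend on $y$ in a Lipschitz way together with their velocities. They cross at $\Phi(y)$, with different velocities by Lemma 3.2. So the crossing time, and hence $\Phi$, is locally Lipschitz. The same argument applies to $\Phi^{-1}$.

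At a point of differentiability, $d\Phi$ is invertible and sends an open subset of the null cone to null vectors. It is therefore conformal. ∎

Consider a configuration at $y$, and write $y^{(1)}=y$ and $y^{(2)}=\Phi(y)$. In $M^{(2)}$, all rays of the three forward bundles pass through $y^{(2)}$. By (4.1), the ray corresponding to $\gamma_1$ is still optimal.

Let $z\in\mho$ be a point slightly after $x_4$ on $\gamma_4$. By (4.1), $y^{(2)}\le x_4$ and $z\notin I^+(y^{(2)})$. So the ray corresponding to $\gamma_4$ passes through $y^{(2)}$ and is optimal. The proof of Lemma 2.6(c) now applies in $M^{(2)}$.

Consequently, given neighbourhoods $U^{(j)}$ of $y^{(j)}$, all sufficiently small supports satisfy, in $M^{(j)}$,
$$(\pi\Gamma_2\cup\pi\Gamma_3)\cap J^+(\operatorname{supp}\phi_1)\cap J^-(\operatorname{supp}\phi_4)\subset U^{(j)},\qquad\bigcap_k\pi\Gamma_k\subset\{y^{(j)}\}. \tag{4.3}$$

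## 5. The 3-wave linearization (revisited)

**Proposition 5.1.** *There is a positive $c\in C\cap H^1_{\rm loc}(\mathbb D^{(1)})$, equal to $1$ on $\mho$, such that*
$$u_f^{(1)}=c\,(u_f^{(2)}\circ\Phi)\qquad\text{for all }f\in\mathscr C. \tag{5.1}$$

Call $y\in\mathbb D^{(1)}$ *good* if there are continuous functions $A_1,A_2$ on $\mathbb R$, with $A_1$ non-constant, such that
$$A_1\big(u_f^{(1)}(y)\big)=A_2\big(u_f^{(2)}(\Phi(y))\big)\qquad\text{for all }f\in\mathscr C. \tag{5.2}$$
We first show that good points are dense.

### 5.1. The leading term

Assume (I), and take a configuration at $y$. In $M^{(2)}$, the measures $h^{-4}w_1w_2w_3w_4\,dx$ have bounded total variation. By (4.3) they concentrate at $\Phi(y)$. They do not depend on $f$. Passing to a subsequence and using (3.3) and Lemma 3.4, we find a constant $\lambda$ with
$$\partial_u^3N^{(1)}\big(y,u_f^{(1)}(y)\big)=\lambda\,\partial_u^3N^{(2)}\big(\Phi(y),u_f^{(2)}(\Phi(y))\big)\qquad\text{for all }f\in\mathscr C.$$
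So $y$ is good unless $N^{(1)}(y,\cdot)$ is a cubic polynomial. Exchanging the two equations and using Lemma 2.5 shows that in the exceptional case $N^{(2)}(\Phi(y),\cdot)$ is also a cubic polynomial.

Let $O$ be the interior of the exceptional set in case (I), and let $O=\mathbb D^{(1)}$ in case (II). It remains to prove that the points of $O$ are good.

### 5.2. The phase shift

Fix $f\in\mathscr C$ and a configuration at $y\in O$. Put $V=n_1^f-n_1^0$ in each spacetime.

**Lemma 5.2.** *In each spacetime, for small supports,*
$$\mathcal I(f)-\mathcal I(0)=h\sum_{k=1}^4\mathcal B_0(w_1,\dots,\tilde w_{k,f}-\tilde w_{k,0},\dots,w_4)+o(h^{d+1}).$$

*Proof.* In case (I), Lemma 3.3 with $\nu=\nu'=1/2$ shows that the sum in (3.1) is $O(h^6)$. Choose $U^{(j)}$ so small that $n_3^f=n_3^0$ there. Outside $U^{(j)}$, on the support of $w_{1,f}w_{4,f}$, both $w_{2,f}$ and $w_{3,f}$ are $O_{L^4}(h^{1+\beta})$ by (4.3). Replacing $n_3^f$ by $n_3^0$ therefore costs $O(h^{4+2\beta})=o(h^5)$. Now expand using $w_{k,f}=w_k+h\tilde w_{k,f}$.

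In case (II), change one factor of (3.1) at a time. Since $G_f^+-G_0^+=-G_f^+VG_0^+$, estimate (3.2) shows that changing the operator costs $O(h^{16/3+2\beta})=o(h^7)$. Changing a wave produces $h$ times a wave of order $1/4$, while the other three have order $\beta$. By Lemma 3.3, the resulting term equals its leading form up to
$$h\,O\big(h^{6+1/4}+h^{5+1/4+\beta}\big)=o(h^7).$$
Finally, in the leading form we may replace the other three waves by the $w_k$, at a cost $O(h^8)$. ∎

A null covector $\xi$ near $\zeta_k$ determines a covector over $\mho$ at time $t(x_k)$, and hence a bicharacteristic in each spacetime. Along it, put
$$\Theta_k(\xi,t)=\int_{t(x_k)}^t\frac{V}{\partial_{\xi_0}p}\,dt' .$$
This function is continuous, and homogeneous of degree $-1$ in $\xi$.

**Lemma 5.3.** *With $y^{(1)}=y$ and $y^{(2)}=\Phi(y)$,*
$$\sum_{k=1}^4\Theta_k^{(1)}\big(\zeta_k,t(y^{(1)})\big)=\sum_{k=1}^4\Theta^{(2)}_k\big(\zeta_k,t(y^{(2)})\big). \tag{5.3}$$

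*Proof.* Fix the profiles and $\delta>0$. Consider one index $k$ in one spacetime, and omit $k$ from the notation. Take a fine smooth partition of unity $b_\iota$ on $\operatorname{supp}a$, with overlap bounded by an absolute constant. Put $w_\iota=w[ab_\iota]$, so that $w=\sum w_\iota$.

If the partition is fine enough, there are smooth functions $\theta_\iota(t)$, vanishing at $t(x_k)$, such that on the bundle of $w_\iota$
$$|V-\theta_\iota'\,\partial_{\xi_0}p|\le\delta,\qquad|\theta_\iota-\Theta|\le C\delta .$$
A direct computation gives
$$\mathcal L(i\theta_\iota w_\iota)=h^{-1}Vw_\iota-h^{-1}e_\iota+i\theta_\iota\phi[ab_\iota]+O_{L^2}(h^{3/2}),\qquad e_\iota=\big(V-\theta_\iota'\,\partial_{\xi_0}p(x,hD)\big)w_\iota .$$
We estimate the effect of the last three terms in $L^4$.

By Lemma 2.1 and (2.8),
$$\limsup h^{-3/2}\|e_\iota\|_{L^2}\le C\delta\|ab_\iota\|.$$
Terms with disjoint profiles have disjoint bundles and are asymptotically orthogonal. So $e=\sum e_\iota$ satisfies $\limsup h^{-3/2}\|e\|_{L^2}\le C\delta$, with $C$ independent of the partition. Let $B$ be a fixed cutoff for the whole bundle. Then (2.4) gives
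$$\limsup h^{-1}\|G^\pm(h^{-1}Be)\|_{L^4}\le C\delta .$$
The term $(1-B)e$ is $o(h^{3/2})$ in $L^2$ and $O(h^{5/2})$ in $\|\cdot\|_*$, as in Lemma 2.4. By (2.4), it contributes $o(h)$.

On the time interval of the source, $\theta_\iota=O(\eta)$. Having fixed the partition, we choose $\eta$ so small that the terms $\theta_\iota\phi[ab_\iota]$ together contribute at most $\delta h$. This is possible because the last bound in (2.8) is uniform in $\eta$. The $O_{L^2}(h^{3/2})$ term contributes $O(h^{3/2})$. Lemma 2.4 now yields
$$\limsup_{h\to0}\,h^{-1}\Big\|\tilde w_f-\tilde w_0+i\sum_\iota\theta_\iota(t)\,w_\iota\Big\|_{L^4}\le C\delta .$$

Insert this into Lemma 5.2 and use (3.3). By locality and (4.3), we may freeze $\theta_\iota(t)$ at $t(y^{(j)})$. Since $w[a]$ is linear in $a$, we get
$$\frac{\mathcal I^{(j)}(f)-\mathcal I^{(j)}(0)}{h^{d+1}}=-\frac{i}{h^{d}}\sum_k\mathcal B_0^{(j)}\big(w_1,\dots,w[\vartheta_k^{(j)}a_k],\dots,w_4\big)+O(\delta)+o(1).$$
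Here $\vartheta_k^{(j)}=\sum_\iota\theta_\iota(t(y^{(j)}))\,b_\iota$ is within $C\delta$ of $\Theta^{(j)}_k(\cdot,t(y^{(j)}))$ on the null cone.

The left side is independent of $j$. By (3.3), $\mathcal B_0^{(1)}-\mathcal B_0^{(2)}=o(h^d)$ for every choice of profiles. So both right sides can be evaluated in $M^{(1)}$ by Lemma 3.4. Letting $h\to0$ and then $\delta\to0$ gives
$$\int\sum_k\Big(\Theta_k^{(1)}\big(\xi_k,t(y^{(1)})\big)-\Theta_k^{(2)}\big(\xi_k,t(y^{(2)})\big)\Big)\,\kappa\prod_la_l(\xi_l)\,d\mu=0 .$$
At $y\in O$ the factor $\kappa$ is nonzero in both cases. Shrinking the supports of nonnegative profiles to the points $\zeta_k$ proves (5.3). ∎

Fix $\gamma_1$, $\zeta_4$ and $x_4$, and let $|\zeta_1|,|\zeta_2|,|\zeta_3|\to\infty$ as in Lemma 2.6(b). By homogeneity, only the terms with $k=4$ survive in (5.3).

Apply this at $y$ and at later points $y_s\to y$ of $\gamma_4$, keeping the same bicharacteristic and the same $x_4$. These points lie in $O$, and $\gamma_4$ remains optimal from them. Subtraction gives
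$$\int_{t(y)}^{t(y_s)}\frac{V^{(1)}}{\partial_{\xi_0}p^{(1)}}\,dt=\int_{t(\Phi(y))}^{t(\Phi(y_s))}\frac{V^{(2)}}{\partial_{\xi_0}p^{(2)}}\,dt$$
along the corresponding bicharacteristics. Since $\Phi$ is Lipschitz, the ratio of the lengths of the two intervals converges along a subsequence, which does not depend on $f$. Hence
$$V^{(1)}(y)=\lambda V^{(2)}(\Phi(y))\qquad\text{for all }f\in\mathscr C,$$
with a constant $\lambda$. This is (5.2) with $A_1(u)=\partial_uN^{(1)}(y,u)-\partial_uN^{(1)}(y,0)$, which is non-constant. So every point of $O$ is good.

### 5.3. Recovery of the waves

*Proof of Proposition 5.1.* Let $y$ be good. In Lemma 2.5, pass to a subsequence along which $v_h^{(2)}(\Phi(y))$ converges to some $b\in\mathbb R$. Applying (5.2) to $f+\alpha f_h$ gives
$$A_1\big(u_f^{(1)}(y)+\alpha\big)=A_2\big(u_f^{(2)}(\Phi(y))+b\alpha\big)\qquad\text{for all }\alpha\in\mathbb R,\ f\in\mathscr C.$$
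Taking $f=0$ shows that $b\neq0$ and $A_2(s)=A_1(s/b)$. Therefore
$$u_f^{(1)}(y)-b^{-1}u_f^{(2)}(\Phi(y))$$
is a period of $A_1$. The periods of a non-constant continuous function form a discrete set. This difference is continuous along polygonal paths in $\mathscr C$ and vanishes at $f=0$, so it vanishes identically.

Good points are dense. By continuity,
$$u_f^{(1)}\,(u^{(2)}_{\tilde f}\circ\Phi)=u^{(1)}_{\tilde f}\,(u_f^{(2)}\circ\Phi)\qquad\text{on }\mathbb D^{(1)},\ \text{for all }f,\tilde f\in\mathscr C.$$
By Lemma 2.5, the waves of neither equation have a common zero in the diamond. This gives (5.1), with $c$ nowhere zero. Locally $c$ is a quotient of continuous $H^1$ functions with nonvanishing denominator. The equality of the data gives $c=1$ on $\mho$, and $\mathbb D^{(1)}$ is connected, so $c>0$. ∎

## 6. Recovery of the conformal factor and the nonlinearity

In this section $\nabla$, $dV$ and inner products refer to $g^{(1)}$.

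**Lemma 6.1.** *We have $\Omega=c$ almost everywhere, and $\Phi$ is $C^1$.*

*Proof.* Let $y$ be a Lebesgue point of $\omega=\Omega^2c^{-2}-1$. Let $\phi[a]$ be a forward source focusing at $y$, with $\|a\|\ne0$, and put $w^{(j)}=G_0^{+}\phi[a]$ in $M^{(j)}$. Differentiating (5.1) at $f=0$ gives $w^{(1)}=c\,(w^{(2)}\circ\Phi)$.

Put $J=\operatorname{Im}(\overline{w^{(1)}}\,\nabla w^{(1)})$. For Lipschitz $\chi$ with compact support in $\mathbb D^{(1)}$, the linear equation gives
$$\int J(\chi)\,dV=\operatorname{Im}\int\overline{w^{(1)}}\,\phi[a]\,\chi\,dx .$$
The same identity holds in $M^{(2)}$ with test function $\chi\circ\Phi^{-1}$. Its right side is the same, since the source is supported in $\mho$. Its left side pulls back to $\int\Omega^2c^{-2}J(\chi)\,dV$. Thus
$$\int\omega\,J(\chi)\,dV=0 .$$

Take $\chi=\chi_0(x)\,\psi((t-t(y))/h)$. Here $\psi$ decreases from $1$ to $0$ on $[-1,1]$, and $\chi_0\in C_c^\infty(\mathbb D^{(1)})$ equals $1$ near the rays of the bundle up to and including $y$. By Lemma 2.4, the term containing $d\chi_0$ is $o(h^2)$. By Lemma 2.3(a), (2.8) and the Lebesgue point property, the other term is
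$$-h^2\Big(\omega(y)\int\operatorname{Im}\big(\overline W\,\mathbf g^{0k}(y)\partial_kW\big)\,dX'+o(1)\Big).$$
This integral is independent of $X^0$. It is nonzero, because $\partial_{\xi_0}p$ has one sign on $\operatorname{supp}a$. Hence $\omega(y)=0$.

Locally, choose four independent continuous future null fields $e_k$ whose geodesics come from $\mho$. Almost everywhere, $d\Phi\,e_k=\lambda_ke_k'$. Here $\lambda_k>0$, and $e'_k$ is the velocity of the corresponding ray, which is continuous. The equations
$$\lambda_k\lambda_l\,g^{(2)}(e_k',e_l')=c^2g^{(1)}(e_k,e_l)\ne0\qquad(k\ne l)$$
determine the $\lambda_k$ as continuous functions. So $d\Phi$ agrees almost everywhere with a continuous field, and $\Phi$ is $C^1$. ∎

*Proof of Theorem 1.1.* Lemma 6.1 gives the first relation in (1.2). Fix $f\in\mathscr C$ and put $v=u_f^{(2)}\circ\Phi$, so that $u_f^{(1)}=cv$. Let $\chi\in H^1\cap L^\infty$ have compact support in $\mathbb D^{(1)}$. Test the first equation against $c\chi$, and the second against $\chi\circ\Phi^{-1}$. Since $c=1$ on $\mho$, the source terms agree, and
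$$\int\nabla(cv)\cdot\nabla(c\chi)+cN^{(1)}(x,cv)\chi\;dV=\int c^2\,\nabla v\cdot\nabla\chi+c^4N^{(2)}(\Phi(x),v)\chi\;dV .$$
The difference of the two gradient terms is $\nabla c\cdot\nabla(cv\chi)$. Therefore, on the open set $\{v\ne0\}$, the distribution $\Box_{g^{(1)}}c$ is a continuous function, and
$$v\,\Box_{g^{(1)}}c=c^3N^{(2)}(\Phi(x),v)-N^{(1)}(x,cv).$$
By Lemma 2.5, these open sets cover $\mathbb D^{(1)}$ as $f$ varies, and $v(x)$ takes every real value at each point $x$. This proves (1.2); for $u=0$ both sides vanish.

If the two spacetimes are the same, then (4.1) and Lemma 2.6(d) give $\Phi=\mathrm{id}$. Hence $c=1$, and (1.2) becomes $N^{(1)}=N^{(2)}$. ∎
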